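# Sharp thresholds for strong well-posedness of stochastic kinetic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly for which $(\alpha,\beta)$ the equation $dX=V\,dt$, $dV=F\,dt+dW$ is strongly well posed for every bounded force that is $C^\alpha$ in position and $C^\beta$ in velocity. The condition is $\alpha\ge 2/3$ or $1/\alpha+1/\beta\le2$. For velocity-independent forces the threshold is therefore $1/2$ rather than $2/3$. In the scale $L^p_vH^s_{p,x}$ of Fedrizzi, Flandoli, Priola and Vovelle, we prove strong well-posedness for $s\ge2/3$, $p\ge 2$ and $p>4d/(3s+1)$. For $d\ge2$ neither the threshold for $s$ nor the threshold for $p$ can be lowered. We also obtain Sobolev flows and well-posedness of the stochastic kinetic equation below regularity $2/3$, with no assumption on $\operatorname{div}_vF$.

## 1. Results

Fix $T>0$ and a $d$-dimensional Brownian motion $W$. We study the SDE for $Z=(X,V)\in\mathbb R^{2d}$,
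$$dX_t=V_t\,dt,\qquad dV_t=F(t,X_t,V_t)\,dt+dW_t,\tag{1}$$
and the stochastic kinetic equation
$$df+(v\cdot\nabla_xf+F\cdot\nabla_vf)\,dt+\nabla_vf\circ dW_t=0,\qquad f(0)=f_0.\tag{2}$$
The only integrability required of a solution of (1) is $\int_0^T|F(t,Z_t)|\,dt<\infty$ a.s. We call (1) *strongly well posed* if strong existence and pathwise uniqueness hold for every initial point.

We use two scales of spaces.

- $Y^s_p=L^p(\mathbb R^d_v;H^s_p(\mathbb R^d_x))$, where $H^s_p$ is the Bessel potential space. These forces are autonomous.
- For $\alpha\in(0,1)$ and $\beta\in(0,\infty)$, $\mathcal C^{\alpha,\beta}$ consists of the bounded Borel forces with
$$\sup_{t,v}\|F(t,\cdot,v)\|_{C^\alpha}+\sup_{t,x}\|F(t,x,\cdot)\|_{C^\beta}<\infty,$$
where $C^\beta$ is the Hölder–Zygmund space. By convention, $\mathcal C^{\alpha,\infty}$ consists of the forces in $L^\infty_tC^\alpha_x$ that do not depend on $v$.

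### Previous results

Fedrizzi, Flandoli, Priola and Vovelle [FFPV] assume $F\in Y^s_p$ with $s>2/3$ and $p>6d$. They prove strong well-posedness, construct a weakly differentiable flow of homeomorphisms, and obtain Sobolev solutions of (2). They show that these solutions are unique if also $\operatorname{div}_vF\in L^\infty$.

Zhang [Z] obtains strong well-posedness and the flow for $F\in L^p_tY^{2/3}_p$ with $p>4d+2$. Hao, Lê and Ling [HLL] prove strong well-posedness in mixed Besov spaces with $x$-index $2/3$, some additional regularity, and $3d/p_x+d/p_v<1$. For $p_x=p_v=p$ this condition is $p>4d$.

In Hölder spaces, strong well-posedness is due to Chaudru de Raynal [C] for $\alpha>2/3$. See [WZ] for a Hölder–Dini refinement at $2/3$ and [CHM] for chains of equations. Weak well-posedness holds under much weaker assumptions [RZ, JKY].

To our knowledge, all previous strong results require at least $2/3$ of a derivative in $x$, and it was not known whether this is necessary. For the *nondegenerate* additive SDE, the corresponding sharpness question was recently settled by Hess-Childs and Rowan [HR].

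### New results

**Theorem 1 (Hölder scale).** Let $d\ge1$, $\alpha\in(0,1)$ and $\beta\in(0,\infty]$. Equation (1) is strongly well posed for every $F\in\mathcal C^{\alpha,\beta}$ if and only if
$$\alpha\ge\frac23\qquad\text{or}\qquad\frac1\alpha+\frac1\beta\le2.\tag{H}$$
If (H) fails, there are a continuous $F\in\mathcal C^{\alpha,\beta}$ and an initial point for which the weak solution is unique in law, pathwise uniqueness fails, and no strong solution exists. For $d\ge2$ this $F$ can be taken autonomous.

**Theorem 2 (Sobolev scale).** Let $s\in(0,1)$ and $p\in(1,\infty)$.

(a) If $s\ge2/3$, $p\ge2$ and $p>4d/(3s+1)$, then (1) is strongly well posed for every $F\in Y^s_p$.

(b) If $d\ge2$, there is a force that belongs to $Y^s_p$ for all $s<2/3$ and all $p$, for which (1) has no strong solution from some initial point.

(c) If $p<4d/(3s+1)$, there is $F\in Y^s_p$ for which (1) has two local solutions from the origin with different laws.

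At $s=2/3$, part (a) lowers the exponents $6d$, $4d+2$ and $4d$ above to $4d/3$ when $d\ge2$. In these dimensions the condition $p\ge2$ is automatic, so only the curve $p=4d/(3s+1)$, $s\ge2/3$, remains undecided.

A *Sobolev solution* of (2) is a progressively measurable $f$ that solves the Itô form of (2) in distributions and satisfies
$$\sup_{t\le T}\mathbb E\|f(t)\|_{W^{1,m}(\mathbb R^{2d})}^m<\infty\qquad\text{for all }m\in[1,\infty).$$
The definition in [FFPV] asks for continuity in $t$ in these norms. We claim the supremum bound, which is the estimate established in their existence proof, and we prove uniqueness in this larger class.

**Theorem 3 (flows and the SPDE).** Let $F=F^1+F^2$, where

- $F^1\in\mathcal C^{\alpha,\beta}$ with $\alpha>2/3$ or $1/\alpha+1/\beta<2$;
- $F^2\in Y^s_p$ with $s\in[2/3,1)$ and $4d/(3s-1)<p<\infty$.

Then (1) is strongly well posed. Its solution has a jointly continuous version $\phi_t(z)$ such that a.s. every $\phi_t$ is a homeomorphism of $\mathbb R^{2d}$. For each $t$, both $\phi_t$ and $\psi_t=\phi_t^{-1}$ are a.s. weakly differentiable, and
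$$\sup_{t\le T}\operatorname*{ess\,sup}_z\ \mathbb E\big[|D\phi_t(z)|^m+|D\psi_t(z)|^m\big]<\infty\qquad\text{for all }m\in[1,\infty).$$
For $f_0\in\bigcap_{1\le m<\infty}W^{1,m}$, the function $f_0\circ\psi_t$ is the unique Sobolev solution of (2).

The hypothesis of Theorem 3 contains that of [FFPV]. The condition on $F^2$ alone has the same scaling as those of [Z, HLL]. What is new here is the range $\alpha\le2/3$ and the removal of the divergence condition.

**Method.** Since $X$ is differentiable, it is enough to bound $\int\nabla_xF\,dt$ along the force-free motion in $L^2(\Omega)$. Unlike in the averaged-field approach of [CG], no time regularity of this integral is needed (Section 3). A velocity-averaging estimate in the spirit of [GLPS] supplies the bound (Section 4). Theorem 2(a) uses Zvonkin's transformation and the extra factor $t$ in the separation of the positions of two solutions (Section 5). The counterexample in Section 7 follows the strategy of [HR]: a random multiscale force separates nearby solutions by anticoncentration.

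## 2. Preliminaries

The *free process* $Z^0$ solves (1) with $F=0$. Its space-time generator and its semigroup are
$$\mathcal L=\partial_t+v\cdot\nabla_x+\tfrac12\Delta_v,\qquad P_tg(x,v)=(g*q_t)(x+tv,v),$$
where $q_t$ is the centred Gaussian density with covariance
$$\begin{pmatrix}t^3/3&t^2/2\\t^2/2&t\end{pmatrix}\otimes \mathrm{Id}.$$
Write $\|\cdot\|_{a,b}$ for the norm of $L^{a,b}=L^b_vL^a_x$. The shear $(x,v)\mapsto(x+tv,v)$ preserves this norm. Differentiating $q_t$ and applying the Hölder and Young inequalities gives
$$|\nabla_vP_tg|+|P_t\nabla_vg|\le C_at^{-1/2}(P_t|g|^a)^{1/a}\qquad(a>1),\tag{3}$$
$$\|\nabla_v^lP_tg\|_{a',b'}\le Ct^{-\frac12\left[l+3d(\frac1a-\frac1{a'})+d(\frac1b-\frac1{b'})\right]}\|g\|_{a,b}\qquad(a\le a',\ b\le b').\tag{4}$$

For a fixed $\gamma\in(0,1)$ and Borel $g$ on $[0,T]\times\mathbb R^{2d}$, put
$$\|g\|_*=\sup_{r\in[0,T]}\ \sup_{0<t\le T}\ t^{\gamma/2}\big\|P_t|g(r,\cdot)|^2\big\|_\infty^{1/2}.$$
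This norm controls the $L^2$ norm of $g(r,\cdot)$ on unit balls, uniformly in $r$ and the ball. It is bounded by $C\|g\|_\infty$. By (4), it is also bounded by $C\sup_r\|g(r)\|_{a,b}$ when $a,b\ge2$ and $3d/a+d/b\le\gamma$.

For an interval $I=[t_0,t_1]\subset[0,T]$, define
$$\mathcal Gg(t,\cdot)=\int_t^{t_1}P_{r-t}\,g(r,\cdot)\,dr,\qquad K(g)=\sup_{I\times\mathbb R^{2d}}\mathcal G|g|,\qquad\varepsilon=|I|^{(1-\gamma)/2}.$$
By (3),
$$K(g)+K(|g|^2)^{1/2}+\|\nabla_v\mathcal Gg\|_\infty+\|\mathcal G\nabla_vg\|_\infty\le C\varepsilon\|g\|_*.\tag{5}$$

The next lemma is essentially known (compare [FFPV, RZ]). We include a proof because we do not assume $\int|F(t,Z_t)|^2dt<\infty$.

**Lemma 4.** Let $\|F\|_*\le M$. From any initial time and point, (1) has a weak solution. Its law is unique and equivalent to that of $Z^0$. For the solution started at time $t_0$ and for $g\ge0$,
$$\mathbb E\int_Ig(t,Z_t)\,dt\le C_MK(g),\qquad\mathbb E\exp\int_Ig(t,Z_t)\,dt\le C_M\ \text{ if }K(g)\le\tfrac14.\tag{6}$$

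*Proof.* The Markov property gives Khasminskii's bound
$$\mathbb E\Big(\int_Ig(t,Z^0_t)\,dt\Big)^k\le k!\,K(g)^k.$$
Splitting $[0,T]$ into short intervals and using (5), we see that $\int|F(t,Z^0_t)|^2dt$ has all exponential moments. Girsanov's theorem then gives a weak solution whose density is positive and bounded in $L^2$ by $C_M$. For this solution, (6) follows from Cauchy–Schwarz.

Now let $Z$ be any solution. Take $I$ so short that $C\varepsilon M\le1/2$ in (5). Let $\tau\in I$ be a stopping time such that $\int_{t_0}^\tau|F(t,Z_t)|dt$ is bounded. For $g\in C_c^\infty$, Itô's formula gives
$$\mathbb E\int_{t_0}^\tau g(t,Z_t)\,dt=\mathbb E\big[\mathcal Gg(t_0,Z_{t_0})-\mathcal Gg(\tau,Z_\tau)\big]+\mathbb E\int_{t_0}^\tau\mathcal Tg(t,Z_t)\,dt,$$
where $\mathcal Tg=F\cdot\nabla_v\mathcal Gg$. The monotone class theorem extends this identity to bounded Borel $g$.

Take $g=|F|\wedge k$, let $k\to\infty$, absorb the last term, and let $\tau\uparrow t_1$. This shows $\mathbb E\int_I|F(t,Z_t)|dt\le C$. By truncation, $\mathbb E\int_I|g(t,Z_t)|dt\le C\|g\|_*$, and the identity holds with $\tau=t_1$ whenever $\|g\|_*<\infty$. Since $\|\mathcal Tg\|_*\le\frac12\|g\|_*$, iteration yields
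$$\mathbb E\int_Ig(t,Z_t)\,dt=\sum_{k\ge0}\mathbb E(\mathcal G\mathcal T^kg)(t_0,Z_{t_0}).$$
By path continuity and induction over intervals, $Z$ has the same one-time marginals as the Girsanov solution. Hence $\mathbb E\int|F(t,Z_t)|^2dt<\infty$. The law of $Z$ is then given by Girsanov's formula [LS, Theorem 7.7]. ∎

## 3. A stability estimate

Call $F$ *smooth* if it is Borel and all its $z$-derivatives of order $\ge0$ are bounded. Then (1) generates a smooth flow $\phi_{r,t}$. Define the seminorm
$$[F]=\sup_{0\le t_0\le t_1\le T}\ \sup_z\ \Big\|\int_{t_0}^{t_1}\nabla_xF(t,Z^0_t)\,dt\Big\|_{L^2(\Omega)},\qquad Z^0_{t_0}=z.$$
For functions on $I\times\mathbb R^{2d}$ we use the BMO-type norm
$$\|u\|_{\mathcal A}=\|u\|_\infty+K(|\nabla_vu|^2)^{1/2}.$$
It satisfies $\|u_1u_2\|_{\mathcal A}\le C\|u_1\|_{\mathcal A}\|u_2\|_{\mathcal A}$.

**Lemma 5.** If $f,g$ are smooth and $u=\mathcal G(f+\operatorname{div}_vg)$, then
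$$\|u\|_{\mathcal A}\le C\big(K(f)+\varepsilon\|g\|_*\big).$$

*Proof.* The bound on $\|u\|_\infty$ follows from (5). Next,
$$\mathcal L(u^2)=|\nabla_vu|^2-2uf-2\operatorname{div}_v(ug)+2g\cdot\nabla_vu,\qquad\mathcal G\mathcal L(u^2)=-u^2\le0.$$
By (5) and Cauchy–Schwarz,
$$K(|\nabla_vu|^2)\le C\|u\|_\infty\big(K(f)+\varepsilon\|g\|_*\big)+C\varepsilon\|g\|_*K(|\nabla_vu|^2)^{1/2}.$$
Young's inequality finishes the proof. ∎

**Proposition 6.** Let $F$ be smooth, $\|F\|_*\le M$, $\Lambda=1+[F]$ and $m\ge1$. There is $C=C(d,\gamma,T,M,m)$ such that, for all $r\le t$ and $z$,
$$\|D\phi_{r,t}(z)\|_{L^m(\Omega)}\le C\Lambda e^{C\Lambda(t-r)},\qquad\mathbb E\big(\det D\phi_{r,t}(z)\big)^{\pm m}\le C.$$

*Proof.* We work on an interval $I=[t_0,t_1]$ that is short in terms of $d,\gamma,T,M,m$. Its length will not depend on $\Lambda$.

*Step 1: two correctors.* Let the $d\times d$ matrices $h$ and $w$ solve
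$$\mathcal Lh+F\cdot\nabla_vh+h\nabla_vF=0,\qquad h(t_1)=\mathrm{Id},$$
$$\mathcal Lw+F\cdot\nabla_vw+h\nabla_xF=0,\qquad w(t_1)=0.$$
Here $(\nabla_vF)_{kj}=\partial_{v_j}F_k$, and similarly for $\nabla_xF$. The Feynman–Kac formula gives smooth solutions.

We have $h_{ik}\partial_{v_j}F_k=\partial_{v_j}(h_{ik}F_k)-F_k\partial_{v_j}h_{ik}$. So each entry of $h-\mathrm{Id}$ has the form in Lemma 5, with $|f|\le C|F||\nabla_vh|$ and $|g|\le C|F||h|$. Thus $\|h-\mathrm{Id}\|_{\mathcal A}\le C\varepsilon M\|h\|_{\mathcal A}$. For short $I$ it follows that
$$\|h-\mathrm{Id}\|_{\mathcal A}\le C\varepsilon M\le\tfrac12.\tag{7}$$

Let $w_0=\mathcal G\nabla_xF$. For $Z^0$ started at $(t,z)$, Itô's formula gives
$$\int_t^{t_1}\nabla_xF(r,Z^0_r)\,dr=w_0(t,z)+\int_t^{t_1}\nabla_vw_0(r,Z^0_r)\,dW_r.$$
Taking second moments, $\|w_0\|_{\mathcal A}\le2[F]$. In the equation for $w-hw_0$, the term $h\nabla_xF$ cancels:
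$$-\mathcal L(w-hw_0)=F\cdot\nabla_vw-(F\cdot\nabla_vh)w_0-h(\nabla_vF)w_0+\sum_k\partial_{v_k}h\,\partial_{v_k}w_0.$$
In the third term on the right, move the derivative off $F$ by the product rule, as above. Lemma 5 and Cauchy–Schwarz give
$$\|w-hw_0\|_{\mathcal A}\le C\varepsilon M\|w\|_{\mathcal A}+C\|h\|_{\mathcal A}\|w_0\|_{\mathcal A}.$$
Hence, for short $I$,
$$\|w\|_{\mathcal A}\le C\Lambda.\tag{8}$$

*Step 2: the linearised flow.* Let $Z_t=\phi_{t_0,t}(z)$ and $(\xi_t,\eta_t)=D\phi_{t_0,t}(z)e$, with $e\ne0$. Then $\dot\xi=\eta$ and $\dot\eta=\nabla_xF\,\xi+\nabla_vF\,\eta$. Set $\zeta=w\xi+h\eta$, with coefficients evaluated at $(t,Z_t)$. Itô's formula gives
$$d\zeta=w\eta\,dt+\sum_k(\partial_{v_k}w\,\xi+\partial_{v_k}h\,\eta)\,dW^k.$$

Let $L=A\Lambda$, with $A$ a large constant, and put
$$y=(L\xi,\zeta),\qquad b=L^{-1}|\nabla_vw|+|\nabla_vh|.$$
By (7) and (8), $|y|\asymp L|\xi|+|\eta|$ with constants independent of $A$ and $\Lambda$. The drift of $y$ is bounded by $CL|y|$ and its diffusion coefficient by $Cb|y|$. Therefore
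$$d\log|y|\le C(L+b^2)\,dt+dN,\qquad d\langle N\rangle\le Cb^2dt,$$
for a martingale $N$. Cauchy–Schwarz and the exponential supermartingale of $2mN$ give
$$\mathbb E|y_{t_1}|^m\le|y_{t_0}|^me^{CmL|I|}\Big(\mathbb E\exp\Big(Cm^2\int_Ib^2(t,Z_t)\,dt\Big)\Big)^{1/2}.$$
By (7) and (8), $K(b^2)\le C(A^{-2}+\varepsilon^2M^2)$. For $A$ large and $I$ short, (6) bounds the last factor.

Split $[r,t]$ into a bounded number of such intervals. Applying the Markov property, with the norm $L|\xi|+|\eta|$ at each step, proves the first estimate.

*Step 3: the determinant.* Let $u=\mathcal G\operatorname{div}_vF$, so that $\|u\|_{\mathcal A}\le C\varepsilon M$. Then
$$\log\det D\phi_{t_0,t_1}(z)=\int_I\operatorname{div}_vF(t,Z_t)\,dt=u(t_0,z)+\int_I\nabla_vu\cdot(F\,dt+dW).$$
For short $I$, (5) and (6) bound the exponential moments of order $\pm m$, as in Step 2. Iterating over intervals proves the second estimate. ∎

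**Corollary 7.** Let $F_n$ be smooth, with flows $\phi^n$, and suppose $\|F_n-F\|_*\to0$. Put $\Lambda_n=1+[F_n]$. Every weak solution $Z$ of (1) satisfies
$$\mathbb E|Z_t-\phi^n_{t_0,t}(Z_{t_0})|\le C\Lambda_ne^{C\Lambda_n(t-t_0)}\|F-F_n\|_*,\tag{9}$$
with $C$ independent of $n$. In particular, (1) is strongly well posed in each of the following cases:

(i) $\sup_n[F_n]<\infty$;

(ii) $[F_n]\le Cn$ and $\|F-F_n\|_*\le Ce^{-cn}$ for some $c>0$.

*Proof.* Subtracting $W$ from the velocity turns both equations into ODEs. The Alekseev–Gröbner formula therefore holds pathwise:
$$Z_t-\phi^n_{t_0,t}(Z_{t_0})=\int_{t_0}^tD_v\phi^n_{r,t}(Z_r)\,(F-F_n)(r,Z_r)\,dr.$$
The map $\phi^n_{r,t}$ is independent of $Z_r$. Proposition 6, (5) and (6) now give (9).

In both cases the right side of (9) tends to zero when $t-t_0$ is below a fixed positive number. So $Z_t$ is a measurable function of $Z_{t_0}$ and the increments of $W$ on $[t_0,t]$, and this function is the same for all solutions. Induction over intervals and the weak existence from Lemma 4 complete the proof. ∎

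## 4. Velocity averaging and sufficiency in Theorem 1

In this section $(\xi,\eta)$ are the Fourier variables dual to $(x,v)$.

**Lemma 8.** Let $\lambda,\mu\ge1$. Let $g$ be bounded, and suppose each $g(t,\cdot)$ has Fourier support in $\{\lambda/2\le|\xi|\le2\lambda\}$. Uniformly in $t_0$, $t_1$ and the starting point $Z^0_{t_0}$,
$$\mathbb E\Big|\int_{t_0}^{t_1}g(t,Z^0_t)\,dt\Big|^2\le C\lambda^{-2/3}\|g\|_\infty^2.$$
If the Fourier supports also lie in $\{|\eta|\le2\mu\}$, the same bound holds with $\mu/\lambda$ in place of $\lambda^{-2/3}$.

*Proof.* We may assume that $g$ is real valued, $\|g\|_\infty\le1$ and $t_0=0$. The second moment equals
$$2\int_0^{t_1}\int_0^{t_1-t}P_t\big[g(t)\,P_hg(t+h)\big](z)\,dh\,dt.\tag{10}$$

The covariance of $q_t$ dominates each of $\operatorname{diag}(t^3/12,0)$ and $\operatorname{diag}(0,t/4)$. Thus
$$\|P_tu\|_\infty\le\min\big\{\|e^{t^3\Delta_x/24}u\|_\infty,\ \|e^{t\Delta_v/8}u\|_\infty\big\}.$$
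If a bounded function $u$ on $\mathbb R^d$ has no frequencies of modulus below $R$, then
$$\|e^{t\Delta}u\|_\infty\le C(1+tR^2)^{-1}\|u\|_\infty.$$
For $tR^2\ge1$ this follows by summing the standard bounds $Ce^{-ct4^jR^2}$ over dyadic blocks, and otherwise it is trivial.

Consequently $\|P_hg(t+h)\|_\infty\le C(1+h^3\lambda^2)^{-1}$. Integrating in $h$ proves the first claim.

For the second claim, the shear in $P_h$ sends a frequency $(\xi,\eta)$ to $(\xi,\eta+h\xi)$. If $h\ge16\mu/\lambda$, every $v$-frequency of the product $g(t)P_hg(t+h)$ therefore has modulus at least
$$h\lambda/2-4\mu\ge h\lambda/4.$$
For these $h$, the integrand in (10) is at most $C(1+th^2\lambda^2)^{-1}$ in absolute value. For the other $h$ it is at most $1$. Hence (10) is at most
$$C\int_0^T\Big(\frac\mu\lambda+\frac1{\lambda\sqrt t}\Big)dt\le C\frac\mu\lambda.\qquad∎$$

**Proof of sufficiency in Theorem 1.** Let $\Delta^x_j$ and $\Delta^v_k$, for $j,k\ge0$, be the Littlewood–Paley blocks in $x$ and in $v$. Let $S^x_n$ and $S^v_n$ be their partial sums. Put $F_n=S^x_nS^v_nF$. Then $F_n$ is smooth and $\|F-F_n\|_\infty\le C2^{-n\min(\alpha,\beta)}$.

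The block $j=0$ contributes $O(1)$ to $[F_n]$. For $j\ge1$, Bernstein's inequality and the first part of Lemma 8 give
$$[\Delta_j^xS_n^vF]\le C2^{j(2/3-\alpha)}.$$

Suppose now that $1/\alpha+1/\beta\le2$. Then $\beta>1$, and $\|\Delta^x_j\Delta^v_kF\|_\infty\le C\min(2^{-j\alpha},2^{-k\beta})$. The second part of Lemma 8 gives
$$[\Delta_j^xS_n^vF]\le C\sum_{k\ge0}2^{(j+k)/2}\min(2^{-j\alpha},2^{-k\beta})\le C2^{j\frac\alpha2\left(\frac1\alpha+\frac1\beta-2\right)}.$$
For $\beta=\infty$ only $k=0$ occurs, and the same final bound holds.

Summing over $j\le n$, we obtain
$$[F_n]\le Cn\ \text{ under (H)},\qquad\sup_n[F_n]<\infty\ \text{ if }\alpha>\tfrac23\text{ or }\tfrac1\alpha+\tfrac1\beta<2.\tag{11}$$
Corollary 7 applies. ∎

## 5. The Sobolev scale

Let $\mathcal R_\lambda=\int_0^\infty e^{-\lambda t}P_t\,dt$ and $p\in[2,\infty)$. We use the kinetic maximal regularity estimate
$$\|\nabla_v^2\mathcal R_\lambda f\|_p+\|\mathcal R_\lambda f\|_{Y^{2/3}_p}+\|\nabla_v\mathcal R_\lambda f\|_{Y^{1/3}_p}\le C_\lambda\|f\|_p.$$
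The bounds on the first two terms come from [Bo, BCLP]; see [FFPV, §3.3]. The third follows from these by the mixed derivative inequality [Z, Lemma 2.1].

The operator $\mathcal R_\lambda$ commutes with Fourier multipliers in $x$. Hence, for $s\in[2/3,1)$,
$$\|\nabla_v^2\mathcal R_\lambda f\|_{Y^s_p}+\|\nabla_x\nabla_v\mathcal R_\lambda f\|_{Y^{s-2/3}_p}\le C_\lambda\|f\|_{Y^s_p}.\tag{12}$$

Since $\|f(\cdot+y,\cdot)-f\|_p\le C|y|^s\|f\|_{Y^s_p}$ and $\int\nabla_xq_t\,dx=0$, we have $\|\nabla_xP_tf\|_p\le Ct^{-3(1-s)/2}\|f\|_{Y^s_p}$. Write $P_t=P_{t/2}P_{t/2}$, apply (4), and integrate in $t$. This gives
$$\|\nabla_x\mathcal R_\lambda f\|_{k,\infty}\le C_\lambda\|f\|_{Y^s_p}\qquad\text{if }k\in[p,\infty],\quad\frac{3d}k>\frac{4d}p+1-3s.\tag{13}$$

Finally, let $\sigma\ge0$ and $c>\max(d/p,\,4d/p-3\sigma)$. Sobolev embedding in $x$ gives
$$Y^\sigma_p\subset L^{a,p}\quad\text{for some }a\in[p,\infty)\text{ with }\frac{3d}a+\frac dp<c.\tag{14}$$
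If $\sigma>0$, we can take $a>p$.

### Proof of Theorem 2(a)

*Step 1: exponents.* The hypotheses imply $p>d$ and $4d/p-3s<1$. By (14), choose $a\in(p,\infty)$ with
$$Y^s_p\subset L^{a,p},\qquad\gamma:=\frac{3d}a+\frac dp<1.$$
In particular, Lemma 4 applies. Define $m$ by $1/m=1/p-1/a$. The number $4d/p+1-3s$ is smaller than both $2$ and $3d/m=4d/p-\gamma$. So we can choose $k\in(m,\infty)$ with
$$\frac{4d}p+1-3s<\frac{3d}k<2.$$

*Step 2: Zvonkin's transformation.* The fractional Leibniz rule [GO] states that
$$\|gh\|_{H^s_p}\le C\big(\|g\|_{H^s_p}\|h\|_\infty+\|g\|_a\|h\|_{H^s_m}\big).$$
By (4), $\nabla_vP_t$ has norm at most $Ct^{-(1+\gamma)/2}$, both from $L^{a,p}$ to $L^\infty$ and from $L^p$ to $L^{m,\infty}$. Apply the Leibniz rule in $x$ and take the $L^p$ norm in $v$:
$$\|F\cdot\nabla_v\mathcal R_\lambda f\|_{Y^s_p}\le C\lambda^{-(1-\gamma)/2}\|F\|_{Y^s_p}\|f\|_{Y^s_p}.$$

For large $\lambda$ we can therefore solve $f=F+F\cdot\nabla_v\mathcal R_\lambda f$ with $\|f\|_{Y^s_p}\le2\|F\|_{Y^s_p}$. Put $U=\mathcal R_\lambda f$. By (4), $U$ and $\nabla_vU$ are bounded and continuous. Taking $\lambda$ large also ensures $\|\nabla_vU\|_\infty\le1/2$.

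Approximate $f$ in $L^{a,p}$ by test functions and pass to the limit in Itô's formula, using (4) and (6). Every solution of (1) then satisfies
$$d\big(V_t+U(Z_t)\big)=\lambda U(Z_t)\,dt+\big(\mathrm{Id}+\nabla_vU(Z_t)\big)dW_t.\tag{15}$$

*Step 3: pointwise increments.* Fix $p_0\in(d,p)$. For continuous $u\in W^{1,p_0}_{\rm loc}(\mathbb R^d)$, Morrey's inequality gives
$$|u(y)-u(y')|\le C|y-y'|\big(\mathcal M|\nabla u|^{p_0}(y)\big)^{1/p_0},$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator. Only one of the two points appears in the maximal function. Define
$$A=C(\mathcal M_x|\nabla_xU|^{p_0})^{1/p_0},\quad B=C(\mathcal M_v|\nabla_v^2U|^{p_0})^{1/p_0},\quad H=C(\mathcal M_x|\nabla_x\nabla_vU|^{p_0})^{1/p_0}.$$
Pass through $(\tilde x,v)$ for $U$, and through $(x,\tilde v)$ for $\nabla_vU$. For $z,\tilde z$ outside a fixed null set we get
$$\begin{aligned}|U(z)-U(\tilde z)|&\le A(z)|x-\tilde x|+\tfrac12|v-\tilde v|,\\ |\nabla_vU(z)-\nabla_vU(\tilde z)|&\le B(z)|v-\tilde v|+H(\tilde z)|x-\tilde x|.\end{aligned}\tag{16}$$

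We use the maximal inequality and its vector-valued form [FS], which says that $\mathcal M_v$ is bounded on $L^b_vL^c_x$ for $1<b,c<\infty$. Together with (12)–(14), they give
$$A\in L^{k,\infty},\qquad B\in L^{a,p},\qquad H\in L^{a_1,p}\ \text{ for some }a_1\ge p\text{ with }\frac{3d}{a_1}+\frac dp<3.$$
Moreover $AB\in L^{a_2,p}$, where $1/a_2=1/a+1/k\le1/p$ and
$$\frac{3d}{a_2}+\frac dp=\gamma+\frac{3d}k<3.$$
By (4), $P_tA\le Ct^{-3d/(2k)}$ and $P_t(B^2)\le Ct^{-\gamma}$. Also $P_t(H^2+A^2B^2)\le Ct^{-c}$ on $(0,T]$ for some $c<3$. By the equivalence of laws in Lemma 4, every solution satisfies
$$\int_0^T\big(A+B^2+t^2H^2+t^2A^2B^2\big)(Z_t)\,dt<\infty\quad\text{a.s.}\tag{17}$$

*Step 4: uniqueness.* Let $Z,\tilde Z$ be solutions with the same noise and initial point. Their laws at each positive time are absolutely continuous, so (16) applies for a.e. $(t,\omega)$. Write $\delta$ for differences between the two solutions, and put
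$$\zeta=\delta V+\delta U,\qquad\zeta^*_t=\sup_{r\le t}|\zeta_r|.$$
By (16), $|\delta V|\le2|\zeta|+2A(Z)|\delta X|$. Since $\delta X_0=0$, Gronwall's lemma gives
$$|\delta X_t|\le2t\exp\Big(2\int_0^tA(Z_r)\,dr\Big)\zeta_t^*.$$
The factor $t$ here matches the weights in (17). By (15)–(17), the drift and diffusion coefficients of $\zeta$ are bounded by $b_1(t)\zeta^*_t$ and $b_2(t)\zeta^*_t$, where $b_1,b_2\ge0$ are adapted and $\int_0^T(b_1+b_2^2)\,dt<\infty$ a.s. Also $\mathbb E(\zeta_T^*)^2<\infty$, because $U$ and $\nabla_vU$ are bounded.

Let $\tau_j$ be the first time at which $\int_0^t(b_1+b_2^2)\,dr=j/10$, capped at $T$. If $\zeta^*_{\tau_j}=0$, Doob's inequality gives
$$\mathbb E(\zeta^*_{\tau_{j+1}})^2\le\Big(\frac2{100}+\frac8{10}\Big)\mathbb E(\zeta^*_{\tau_{j+1}})^2.$$
By induction $\zeta=0$, and so $Z=\tilde Z$. Strong existence follows from Lemma 4 and the Yamada–Watanabe theorem. ∎

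### Proof of Theorem 2(c)

We localise the classical Peano-type example. Choose $\nu>1$ with $\nu+3s<4d/p$, and write $v=(v_1,v')$. Let $\chi,\theta$ be smooth, compactly supported and equal to $1$ near the origin. Set
$$F(x,v)=\chi(x,v)\,\theta\Big(\frac x{|v_1|^3},\frac{v'}{|v_1|}\Big)\frac{\operatorname{sgn}v_1}{|v_1|^\nu}\,e_1,$$
with $F=0$ when $v_1=0$.

Apart from the factor $\chi$, this function is smooth off the origin and homogeneous of degree $-\nu$ under $(x,v)\mapsto(\lambda^3x,\lambda v)$. Its dyadic piece at scale $2^{-j}$ has $Y^s_p$ norm $O(2^{j(\nu+3s-4d/p)})$. Hence $F\in Y^s_p$.

For each choice of sign there is a nonnegative adapted solution of
$$R^\pm_t=\int_0^t(R^\pm_r)^{-\nu}\,dr\pm W^1_t.$$
Indeed, solutions started at $\delta>0$ never reach zero, by Feller's test. They decrease as $\delta\downarrow0$, and monotone convergence applies.

Put $\kappa=1/(1+\nu)<1/2$. Considering the last time before $t$ at which $R^\pm\le t^\kappa$, we get
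$$R^\pm_t\le2t^\kappa+2\sup_{r\le t}|W_r|\le3t^\kappa$$
for small $t$. Inserting this bound in the equation gives $R^\pm_t\ge ct^\kappa$ for small $t$.

Take $V=(\pm R^\pm,W')$ and $X_t=\int_0^tV_r\,dr$. Then $|X_t|/|V^1_t|^3\to0$ and $|V_t'|/|V^1_t|\to0$ as $t\downarrow0$. Both cutoffs therefore equal $1$ up to a positive stopping time. We obtain two local solutions, one with $V^1>0$ and one with $V^1<0$ for small $t>0$. ∎

## 6. Proof of Theorem 3

*Step 1: approximation.* Let $G\in C_c^\infty$ and $w=\nabla_x\mathcal R_1G$. Since $p>4d/(3s-1)$, estimate (13) holds with $k=\infty$. Also (14) applies with $\sigma=s-2/3$ and $c=1$. Choosing $\gamma<1$ close to $1$ and using (12), we get
$$\|G\|_*+\|w\|_\infty+\|\nabla_vw\|_*\le C\|G\|_{Y^s_p}.$$
By Itô's formula,
$$\int_{t_0}^{t_1}\nabla_xG(Z^0_t)\,dt=w(Z^0_{t_0})-w(Z^0_{t_1})+\int_{t_0}^{t_1}w(Z^0_t)\,dt+\int_{t_0}^{t_1}\nabla_vw(Z^0_t)\,dW_t.$$
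Hence $[G]\le C\|G\|_{Y^s_p}$.

Approximate $F^2$ in $Y^s_p$ by test functions, and approximate $F^1$ as in (11). This gives smooth $F_n$ with $\|F_n-F\|_*\to0$ and $\sup_n[F_n]<\infty$. By Corollary 7, (1) is strongly well posed, and $\phi^n_t(z):=\phi^n_{0,t}(z)$ converges in probability to the solution.

*Step 2: the flow.* For fixed $t$, the reversed path $(X_{t-r},-V_{t-r})$ solves (1) with force $F_n(t-r,x,-v)$ and noise $W_t-W_{t-r}$. Our hypotheses are invariant under this reversal. So Proposition 6 and Corollary 7 also apply to $\psi^n_t=(\phi^n_t)^{-1}$, uniformly in $t$ and $n$.

By (5) and (6), $\int|F_n|^2dt$ has bounded moments along solutions. Thus $\phi^n_{r,t}(z)-z$ and $(\phi^n_{r,t})^{-1}(z)-z$ are $O\big((1+|z|)(t-r)^{1/2}\big)$ in every $L^m(\Omega)$. In the compositions
$$\phi^n_t=\phi^n_{r,t}\circ\phi^n_r,\qquad\psi^n_t=\psi^n_r\circ(\phi^n_{r,t})^{-1},$$
the two factors are independent. Consequently both $\Phi=\phi^n$ and $\Phi=\psi^n$ satisfy
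$$\|\Phi_t(z)-\Phi_r(z')\|_{L^m(\Omega)}\le C_m\big(|z-z'|+(1+|z|)|t-r|^{1/2}\big).$$

Kolmogorov's criterion upgrades pointwise convergence in probability to locally uniform convergence in $(t,z)$, in probability. The limits $\phi$ and $\psi$ are continuous and mutually inverse for all $t$. The derivative bounds of Proposition 6 pass to the limit by weak compactness in $L^m(\Omega\times B)$, for each ball $B$ and $m>1$.

*Step 3: existence for (2).* Choose $f^n_0\in C_c^\infty$ converging to $f_0$ in every $W^{1,m}$, and hence uniformly. Then $f^n(t)=f^n_0\circ\psi^n_t$ solves (2) with force $F_n$. Changing variables and using Proposition 6 with Cramer's rule,
$$\mathbb E\|f^n(t)\|^m_{W^{1,m}}\le C\|f_0^n\|^m_{W^{1,m}}\sup_z\mathbb E\Big[\big(1+|(D\phi^n_t(z))^{-1}|^m\big)\det D\phi^n_t(z)\Big]\le C_m.$$

For each $t$, $f^n(t)\to f(t)=f_0\circ\psi_t$ in $L^2(\Omega\times B)$ for every ball $B$, and $f$ inherits these bounds. Moreover $Df^n\rightharpoonup Df$ in $L^2(\Omega\times[0,T]\times\mathbb R^{2d})$, while $F_n\to F$ strongly in $L^2_{\rm loc}$. Every term of the weak Itô formulation therefore converges weakly in $L^2(\Omega)$. So $f$ is a Sobolev solution.

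*Step 4: uniqueness for (2).* Let $f$ be a Sobolev solution with $f_0=0$. Mollify in $z$, apply Itô's formula to the square, take expectations and remove the mollification. The last step is justified because $F\in L^2_{\rm loc}$ and $f,Df$ have all moments. Thus $g=\mathbb Ef^2\in L^\infty_tW^{1,4}$ solves
$$\partial_tg=\big(\tfrac12\Delta_v-v\cdot\nabla_x\big)g-F\cdot\nabla_vg,\qquad g(0)=0.$$
Since $F$ is uniformly locally $L^2$, Schwartz test functions are admissible. After the reflection $v\mapsto-v$, the function $g$ is therefore given by Duhamel's formula for $P_t$. The reflected force satisfies the same hypotheses.

By (3) with $a=4/3$ and Hölder's inequality,
$$|\nabla_vP_t(Fu)|\le Ct^{-(1+\gamma)/2}\|F\|_*(P_t|u|^4)^{1/4}.$$
As $P_t$ preserves Lebesgue measure, it follows that
$$\|\nabla_vg(t)\|_4\le C\int_0^t(t-r)^{-(1+\gamma)/2}\|\nabla_vg(r)\|_4\,dr.$$
The singular Gronwall lemma gives $\nabla_vg=0$. Duhamel's formula then gives $g=0$, so $f=0$. ∎

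## 7. Forces with no strong solution

We prove necessity in Theorem 1, and Theorem 2(b). The force acts in stages. Each stage is a short burst of independent random kicks followed by a longer free flight. With high probability, each stage doubles a lower bound on the distance between two particles.

### 7.1 Construction

Fix $\alpha_0\in[\frac12,\frac23]$ and put $\beta_0=\alpha_0/(2\alpha_0-1)\in[2,\infty]$. Set $\kappa=0$ if $\alpha_0=1/2$, and $\kappa=1$ otherwise. For $n\ge n_0$, with $n_0$ large, define
$$\ell_n=2^{-n},\qquad\tau_n=\frac{\ell_n^{2-2\alpha_0}}n,\qquad a_n=\frac{n^8\ell_n}{\sqrt{\tau_n}}=n^{17/2}\ell_n^{\alpha_0},$$
$$N_n=\lfloor n^{-8}/\tau_n\rfloor,\qquad\sigma_{n,j}=\frac1n+j\tau_n.$$

Take a nonzero $\varrho\ge0$ in $C_c^\infty(0,1)$. Take $\theta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac34,\frac34]$. Let $U_{n,j,k}$ be independent and uniform on $[-1,1]$, with joint law $\mathbb Q$, and independent of $W$. Define
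$$g_{n,j}(y)=\sum_{k\in\mathbb Z}U_{n,j,k}\,\theta(y-k),$$
$$f_n(\sigma,y,u)=a_n\sum_{j=0}^{N_n-1}\varrho\Big(\frac{\sigma-\sigma_{n,j}}{\tau_n}\Big)\,g_{n,j}\Big(\frac{y-\kappa(\sigma-\sigma_{n,j})u}{\ell_n}\Big).$$
The function $f_n$ is supported in $\frac1n<\sigma<\frac1n+n^{-8}$. Put $F=\sum_{n\ge n_0}F_{(n)}$, where
$$\begin{aligned}d=1:&\quad F_{(n)}(t,x,v)=\chi(x,v)\,f_n(t,x,v),&&z_0=0;\\ d\ge2:&\quad F_{(n)}(x,v)=\chi(x,v)\,f_n(x_1,x_2,v_2/v_1)\,e_2,&&z_0=(0,e_1).\end{aligned}$$
Here $\chi$ is smooth and equals $1$ near $z_0$. If $\kappa=1$, it has compact support, contained in $\{v_1>1/2\}$ when $d\ge2$. If $\kappa=0$, then $f_n$ does not depend on $u$. In that case we take $\chi=\chi(x)$ with compact support, so that $F$ does not depend on $v$.

For every value of the coefficients $U$,
$$\|F_{(n)}\|_\infty\le Ca_n,\qquad\|\nabla_xF_{(n)}\|_\infty\le C\frac{na_n}{\ell_n},\qquad\|\nabla_v^iF_{(n)}\|_\infty\le C_ia_n\ell_n^{-i(2\alpha_0-1)}.$$
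Interpolating and summing over $n$, we see that $F$ is bounded and continuous, and that
$$F\in\mathcal C^{\alpha,\beta}\quad\text{for all }\alpha<\alpha_0,\ \beta<\beta_0.\tag{18}$$
When $\alpha_0=1/2$, the value $\beta=\infty$ is also allowed.

**Proposition 9.** For $\mathbb Q$-a.e. $U$, equation (1) started at $z_0$ has no strong solution, and pathwise uniqueness fails.

This implies the remaining claims. Suppose (H) fails. If $\beta<2$, take $\alpha_0=2/3$. If $2\le\beta<\infty$, take $\beta_0$ slightly larger than $\beta$, so that $\alpha_0>\alpha$. If $\beta=\infty$, take $\alpha_0=1/2$. In each case $F\in\mathcal C^{\alpha,\beta}$ by (18), and Lemma 4 gives weak well-posedness. This proves necessity in Theorem 1.

For $d\ge2$ and $\alpha_0=2/3$, the force is autonomous and compactly supported. By (18) it belongs to $Y^s_p$ for all $s<2/3$ and all $p$. This proves Theorem 2(b).

### 7.2 One stage

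Call the *active* coordinate the only coordinate if $d=1$, and the second coordinate if $d\ge2$. Let $Z^m$ and $\tilde Z^m$ solve (1) with the smooth force $\sum_{n\le m}F_{(n)}$ and the same $W$. The first starts at $z_0$. The second starts at $z_0$ shifted by $6\ell_m$ in the active position coordinate.

The two solutions share a clock $S$ with speed $R=\dot S$, and this clock does not depend on $U$:
$$(S_t,R_t)=(t,1)\ \text{ if }d=1,\qquad(S_t,R_t)=\Big(t+\int_0^tW^1_r\,dr,\ 1+W_t^1\Big)\ \text{ if }d\ge2.$$

Fix a Brownian path whose modulus of continuity is $O(\sqrt{h\log(1/h)})$. Almost every path has this property. In this subsection, constants may depend on the path but not on $n$, $m$ or $U$.

The forces are uniformly bounded. So there is $T_0\in(0,T]$, depending only on the path, such that on $[0,T_0]$ we have $\frac12\le R\le2$ and, for all large $m$, both solutions stay in $\{\chi=1\}$. For large $n$, let $T_n=S^{-1}(1/n)<T_0$. Write $X,V$ and $\tilde X,\tilde V$ for the active coordinates of $Z^m$ and $\tilde Z^m$.

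**Lemma 10.** Let $n$ be large and $m\ge n$. Condition on all $U_{n',j,k}$ with $n'>n$. On the event $|X_{T_n}-\tilde X_{T_n}|\ge6\ell_n$, the conditional $\mathbb Q$-probability that
$$|X_{T_{n-1}}-\tilde X_{T_{n-1}}|<6\ell_{n-1}$$
is at most $Cn^{-2}$.

*Proof.* The conditioning fixes both states at time $T_n$. Drop the index $n$ from the parameters, and write $\|\cdot\|_2$ for the conditional $L^2(\mathbb Q)$ norm. Let
$$t_j=S^{-1}(\sigma_j),\qquad J_j=[t_j,t_{j+1}],\qquad\varrho_j(t)=\varrho\big((S_t-\sigma_j)/\tau\big).$$
Then $t_0=T_n$ and $\tau/2\le|J_j|\le2\tau$. Also $T_{n-1}-t\asymp n^{-2}$ for $t\in[t_0,t_N]$. Put
$$\Gamma=a\tau\sqrt N\asymp n^4\ell,\qquad\eta=\Gamma N\tau/\ell\asymp n^{-4}.$$

*Step 1: replacing the trajectory by the free one.* On $J_j$, the force on the first particle is
$$b(t)=a\varrho_j(t)g_j(y_t),\qquad y_t=\frac{X_t-\kappa(S_t-\sigma_j)V_t/R_t}{\ell}.$$
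For $t\in J_j$, define $y^j_t$ by the same formula, using the trajectory whose force is switched off at time $t_j$. Define $y^0_t$ likewise, using the trajectory $(X^0,V^0)$ whose force is switched off at time $t_0$. Then $y^j$ depends only on $g_0,\dots,g_{j-1}$, and $y^0$ is deterministic. Since $|b|\le Ca$,
$$|y_t-y^j_t|\le Ca\tau^2/\ell\le C\eta\qquad(t\in J_j).$$

The functions $g_j$ are uniformly bounded and uniformly Lipschitz. For a deterministic weight $\omega$ with $|\omega|\le1$, it follows that
$$\int_{t_0}^{t_N}\omega b\,dt=\sum_ja\int_{J_j}\omega\varrho_j\,g_j(y^j_t)\,dt+O(Na^2\tau^3/\ell).\tag{19}$$
The remainder is $O(\Gamma\eta)$, because $Na^2\tau^3/\ell=\Gamma^2\tau/\ell\le\Gamma\eta$. The summands are martingale differences bounded by $Ca\tau$. Hence $\|\int\omega b\,dt\|_2\le C\Gamma$.

For $t\le t_N$, apply this bound with $\omega(r)=1_{r\le t}$ and with $\omega(r)=(t-r)_+/(2N\tau)$. We obtain
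$$\|V_t-V^0_t\|_2\le C\Gamma,\qquad\|X_t-X^0_t\|_2\le C\Gamma N\tau.$$
Therefore $\|y^j_t-y^0_t\|_2\le C\eta$ on $J_j$.

The variables $a\int_{J_j}\omega\varrho_j\,[g_j(y^j_t)-g_j(y^0_t)]\,dt$ are again martingale differences, now with $L^2$ norm at most $Ca\tau\eta$. So (19) improves to
$$\Big\|\int_{t_0}^{t_N}\omega b\,dt-\sum_ja\int_{J_j}\omega\varrho_j\,g_j(y^0_t)\,dt\Big\|_2\le C\Gamma\eta.$$

No force acts on $[t_N,T_{n-1}]$. Apply the last estimate to both particles, with $\omega$ proportional to $T_{n-1}-t$. This gives
$$X_{T_{n-1}}-\tilde X_{T_{n-1}}=c_0+\sum_{j,k}c_{j,k}U_{n,j,k}+\mathcal E,\qquad\|\mathcal E\|_2\le Cn^{-2}\Gamma\eta\le Cn^{-2}\ell.\tag{20}$$
Here $c_0$ is deterministic, and so are the coefficients
$$c_{j,k}=a\int_{J_j}(T_{n-1}-t)\,\varrho_j(t)\big[\theta(y^0_t-k)-\theta(\tilde y^0_t-k)\big]dt.$$
Only finitely many of them are nonzero.

*Step 2: many coefficients are large.* We first show that $y^0$ and $\tilde y^0$ vary by at most $1/4$ on each $J_j$. If $\kappa=0$, the variation is $O(\tau/\ell)=O(1/n)$. If $\kappa=1$, then
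$$y^0_t-y^0_{t_j}=\frac1\ell\int_{t_j}^tR_r\Big(\frac{V^0_r}{R_r}-\frac{V^0_t}{R_t}\Big)dr=O\Big(\frac{\tau^{3/2}\sqrt n}\ell\Big)=O(1/n).$$
The last equality uses $\alpha_0\le2/3$.

The two particles have the same noise, so $D(t)=X^0_t-\tilde X^0_t$ is affine. By assumption $|D(t_0)|\ge6\ell$. Call $j$ *bad* if $|D(t_j)|<3\ell$, and *good* otherwise.

If a bad index exists, then $D$ vanishes at some $t_0+t_*$ with $t_*>0$. Every bad $j$ then satisfies $t_*/2<t_j-t_0<3t_*/2$. Since $j\tau/2\le t_j-t_0\le2j\tau$, all bad indices lie in $[j_*,12j_*)$, where $j_*$ is the smallest one. Thus at least $N/12$ indices are good.

For good $j$, let $k$ be an integer nearest to $X^0_{t_j}/\ell$. Throughout $J_j$ we have $\theta(y^0_t-k)=1$ and $\theta(\tilde y^0_t-k)=0$. Hence $c_{j,k}\ge c\,a\tau n^{-2}$, and
$$\Sigma:=\Big(\sum_{j,k}c_{j,k}^2\Big)^{1/2}\ge cn^{-2}\Gamma\ge c'n^2\ell.$$

*Step 3: anticoncentration.* Ball's theorem [Ba] says that every hyperplane section of the unit cube has volume at most $\sqrt2$. It implies that the density of $\sum c_{j,k}U_{n,j,k}$ is bounded by $1/\Sigma$. Since $6\ell_{n-1}=12\ell$, (20) bounds the probability in the lemma by
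$$\frac{26\ell}\Sigma+\frac{\|\mathcal E\|_2^2}{\ell^2}\le Cn^{-2}.\qquad∎$$

### 7.3 Proof of Proposition 9

Let $D_m=\sup_{t\le T}|Z^m_t-\tilde Z^m_t|$. No force acts before time $T_m$, so the separation at that time is $6\ell_m$. Apply Lemma 10 to the stages $m,m-1,\dots,n+1$. For a.e. Brownian path, all large $n$ and all $m>n$,
$$\mathbb Q(D_m<\ell_n)\le C(W)/n.$$
The reverse Fatou lemma and dominated convergence give
$$\lim_{n\to\infty}\limsup_{m\to\infty}\,(\mathbb P\otimes\mathbb Q)(D_m<\ell_n)=0.$$
Let $E$ be the measurable set of $U$ for which $D_m\to0$ in $\mathbb P$-probability. For every $n$,
$$\liminf_m\,(\mathbb P\otimes\mathbb Q)(D_m<\ell_n)\ge\mathbb Q(E).$$
Hence $\mathbb Q(E)=0$.

Fix $U\notin E$. We conclude by the compactness argument of [GK]. The laws of $(Z^m,\tilde Z^m,W)$ are tight, and the truncated forces converge uniformly to the bounded continuous $F$. Every limit point is therefore a pair of solutions of (1) from $z_0$, driven by the same Brownian motion in their joint filtration. Since $U\notin E$, some limit point is not concentrated on the diagonal. So pathwise uniqueness fails.

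Finally, $W$ is a functional of $Z$ by (1). Thus Lemma 4 gives uniqueness of the joint law of $(Z,W)$. If one solution were a measurable function of $W$, every solution would be that same function of $W$. Pathwise uniqueness would follow, which is a contradiction. So no strong solution exists. ∎
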